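# A constant-factor approximation for the Santa Claus problem in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic O(1)-approximation for max-min load balancing on unrelated machines (the general Santa Claus problem) that runs in time $n^{O(\log n)}$. The best previous guarantee in quasi-polynomial time, from 2009, was polylogarithmic.

## 1. Introduction

Load balancing is well understood when machines have a constant number of types. Kones and Levin [KL] give an EPTAS for a broad family of objectives, and Jansen and Maack [JM] give one for the max-min objective. The central open questions concern unrelated machines, where the number of types is unbounded. Can the factor 2 of [LST] for makespan be beaten? Does the max-min objective admit a constant factor?

We address the second question. In the *Santa Claus problem*, player (machine) $p$ has an integer value $v_{pj}\ge0$ for item (job) $j$. The items must be distributed so as to maximize the minimum total value of a player. Let $n$ be the number of players plus items.

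**Previous results.**

- Chakrabarty, Chuzhoy and Khanna [CCK] obtain ratio $\tilde O(n^\varepsilon)$ in time $n^{O(1/\varepsilon)}$ for $\varepsilon=\Omega(\log\log n/\log n)$. This gives a polylogarithmic ratio in quasi-polynomial time, which to our knowledge has not been improved.
- Ratios below 2 are NP-hard [BD].
- Constant ratios are known for the restricted case $v_{pj}\in\{0,v_j\}$ [F, AKS]. They rely on the configuration LP, whose gap in general is polynomial [BS].
- For the special case of max-min degree arborescences [BCG], Bamas and Rohwedder [BR] obtain ratio $\mathrm{poly}(\log\log n)$ in quasi-polynomial time. They leave open whether the general problem admits even a sublogarithmic ratio.
- A ratio $2-\Omega(1)$ for makespan would imply a constant ratio for Santa Claus [BLMRS].

**Theorem.** *There is an absolute constant $\alpha_0$ such that, for every $\alpha\ge\alpha_0$, the Santa Claus problem has a deterministic $\alpha$-approximation algorithm with running time $n^{O(1+\log n/\log\alpha)}$ times a polynomial in the input length.*

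Thus $\alpha_0$-approximation is not NP-hard unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$.

The theorem also has a consequence for makespan. By [BLMRS, Theorem 2], an $\alpha$-approximation for two-value Santa Claus yields a $(2-1/\alpha)$-approximation for unrelated-machine makespan with processing times in $\{a,b,\infty\}$. We therefore get ratio $2-1/\alpha_0$ for that problem in quasi-polynomial time, improving their $2-1/\mathrm{polylog}(n)$.

The constant $\alpha_0$ is enormous. We do not obtain a constant ratio in polynomial time, nor a ratio below 2 for general makespan.

**Approach.** A player who takes small items may displace other players from their big items. Those players then need small items, and so on. We record such cascades in a *plan*, which uses a separate copy of the item set for each of several *types*. A plan with $m$ types can be rounded with loss $O(m)$ (Section 2). A recursive greedy algorithm finds a plan with polylogarithmically many types (Section 4). We then repeatedly reduce the number of types until it is constant (Sections 5 and 6). Over all reductions, each bundle loses a constant factor at most once, and its other losses are summable.

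Several ingredients come from earlier work:

- clustering [BS];
- layering and congestion [BCG, CCK];
- thinning trees and pruning them from below [BR];
- the matroid view of big items [DRZ];
- recursive greedy search [C+];
- iteration with summable losses [F].

Logarithms are in base 2.

## 2. Plans

Fix a sufficiently small power of two $\eta$. By binary search and scaling, it suffices to find an allocation of value $\eta$ whenever the optimum is at least 1.

Item $j$ is *big* for $p$ if $v_{pj}\ge\eta$. If $1/(4n)\le v_{pj}<\eta$, we call $e=(p,j)$ a *pair of $p$*, and round its value down to a power of two $v(e)=2^{-k(e)}$. All other values are ignored.

If the optimum is at least 1, there is an *ideal solution*. It consists of a set $L$ of players, a set $S^*$ of pairs with distinct items, and a matching of the players outside $L$ to big items not used by $S^*$. The set $S^*_p$ of pairs of each $p\in L$ has value at least $1/4$.

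An ideal solution gives a point with $y=\mathbf 1_L$ in the polytope
$$y_p+\sum_{j\text{ big for }p}z_{pj}=1,\qquad \sum_p z_{pj}\le1,\qquad y,z\ge0. \tag{1}$$

**Lemma 1.** *From a point of (1), one can compute in polynomial time a set $B$ of players and disjoint sets of players, called groups, such that:*

*(a) $B$ can be matched to big items, and $y(G)\ge1/8$ for every group $G$.*

*(b) If a set $A$ meets every group, then big items can be distributed so that each player in $B\setminus A$ gets one and each player outside $A\cup B$ gets two.*

*Proof.* Cancel cycles in $z$, preserving its marginals, until its support is a forest. Root each tree at a player. If an item $j$ has a child $q$ with $z_{qj}>1/2$, regard $j$ as an edge joining $q$ to the parent of $j$. Otherwise call $j$ a spare item of its parent. The edges partition the players into trees, called clusters.

A cluster with a spare item can be matched completely, and we put all its players in $B$. In any other cluster $C$, all $z$-mass lies on its $|C|-1$ edges, except for at most $1/2$ at its top player. Hence $y(C)\ge1/2$. Choose a centroid $c$, so that each component of $C-c$ has $y$-mass at most $y(C)/2$. Put $C-c$ in $B$, and match each of these players to its edge towards $c$.

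If $y_c\ge y(C)/4$, make $\{c\}$ a group. Otherwise collect components of $C-c$ in decreasing order of mass until their mass reaches $y(C)/4$. It is then at most $y(C)/2$. These components form one group, and the remaining components form a second. This proves (a).

If $A$ meets both groups, there are two edge-disjoint paths from $c$ to $A$. Reassign each edge of these paths to its endpoint nearer $c$. This proves (b). ∎

We use the following transversal matroid. Its elements are the players and arbitrarily many copies of each pair. A set is independent if its elements can be assigned distinct items, with each player getting a big item and each pair getting its own item. A set $X$ of pairs is *supported by* a set $A$ of players if $X\cup(B\setminus A)$ is independent.

Let $X$ be supported by $A$, and fix an order on $X$. For a set $Y$ of further matroid elements, define
$$Z(Y)=\{e\in X:\ e\text{ is spanned by }(B\setminus A)\cup Y\cup\{e'\in X:e'<e\}\}.$$

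**Lemma 2.**

*(a) There is a partial injection $f:X\to A$ such that every $X'\subseteq X$ is supported by $f(X')$.*

*(b) $Z$ is monotone, $Z(\emptyset)=\emptyset$, and adding one element to $Y$ adds at most one element to $Z(Y)$.*

*(c) Let $X'+e\subseteq X\setminus Z(Y)$ with $e\notin X'$, and let $V\subseteq B\cup Y\cup X'$ be independent. Then either $V+e$ is independent, or $V+e-q$ is independent for some player $q\in A\setminus Y$.*

*Proof.* (a) Superimpose a matching of $B$ and a matching of $X\cup(B\setminus A)$. The alternating paths starting in $X$ are disjoint. The path from $e$ ends at an item unused by the first matching, or at a player $f(e)\in A$. Switch the first matching along the paths from $X'$.

(b) The set $X\setminus Z(Y)$ is the greedy basis of $X$ after contracting $(B\setminus A)\cup Y$. Contracting one more element lowers the rank by at most one.

(c) Since $X'+e$ is independent in this contraction, a circuit in $V+e$ contains an element outside $(B\setminus A)\cup Y\cup(X'+e)$. Take that element as $q$. ∎

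A *scheme* is a finite digraph with a start vertex. Its vertices are called *states*, and each state $c$ has a *modulus* $r(c)$, a power of two. A *type* is a tuple $(c,a)$ with $a\in\mathbb Z/r(c)$. The type $(c',a')$ is a *$k$-successor* of $(c,a)$ if $c\to c'$ is an arc and
$$a'\equiv a+k\pmod{\min(r(c),r(c'))}.$$
The number of $k$-successors is $\sum_{c\to c'}\max(1,r(c')/r(c))$. We call this the *spread* of $c$.

A *plan* on a scheme consists of the following.

- For each type $t$, a set $A_t$ of players and a set $X_t$ of pairs supported by $A_t$. We call $(p,t)$ with $p\in A_t$ an *agent*.
- For each agent $(p,t)$, a *bundle* of pairs of $p$. Each pair $e$ in it is assigned to a $k(e)$-successor $t'$ of $t$ with $e\in X_{t'}$.

We require that the players of the agents at the start state meet every group.

**Lemma 3.** *A plan with $m$ types whose bundles all have value at least $4m\eta$ yields, in polynomial time, an allocation of value at least $\eta$.*

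*Proof.* Let $A=\bigcup_tA_t$. Combine the distribution of Lemma 1(b), with coefficient $1/2$, and assignments of the independent sets $X_t\cup(B\setminus A)$, each with coefficient $1/(2m)$. Each item is used to an extent of at most 1. A player outside $A$ gets mass at least 1 of big items. A player in $A$ gets value at least $2\eta$ from pairs. Discard everything else.

Now round as in [ST, BD]. Sort each player's fractions by decreasing value and cut them into slots of mass 1. By integrality of bipartite matching, all full slots can be matched to distinct items that occur in them. Every player outside $A$ gets a big item. The item matched to a slot is worth at least the contents of the next slot. So a player in $A$ loses at most the value of the first slot, which is at most $\eta$. ∎

## 3. A ledger for building plans

Both of our constructions make *purchases* and keep them in a ledger. A purchase is a tree of *records*. Each record has a generation and a weight, and every weight is a power of two. There are two kinds of records.

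- An *activation* names a player. The root of a purchase is an activation of generation 0.
- A *claim* is a fresh copy of a pair $e$. It is owned by an activation of that pair's player in the preceding generation. Its weight is at least $v(e)$ times its owner's weight.

Every non-root activation is attached to a claim of the same generation and weight. A claim has at most one attached activation. Records are initially live and may be killed, but dead records stay in the ledger.

A claim is either *direct*, or is placed in a *bin* together with its attached activation. The records in a bin have the same generation $g$, and the logarithms of their weights are congruent modulo a number $\rho_g$. For each weight $\lambda$ in this residue class, the bin has a *view*
$$V(\lambda)=\{\text{live claims of weight}\ge\lambda\}\ \cup\ \big(B\setminus\{\text{players with a live activation of weight}\ge\lambda\}\big),$$
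where only records in that bin count. We keep all views independent. In particular, the live claims of a bin are supported by the players of its live activations.

**Insertion.** A claim $e$ of weight $\lambda$ may be inserted alone if $V(\lambda)+e$ is independent. Otherwise it may be inserted with an activation of $q$, provided $V(\lambda)+e-q$ is independent.

**Repair.** Inserting a claim or killing an activation adds at most one element to each view, so it creates at most one circuit there. Process the views by decreasing weight. Apart from its claims of weight exactly $\lambda$, the view $V(\lambda)$ is contained in the preceding view. Hence any circuit contains such a claim, and we kill one.

**Cleanup.** Fix $\delta>0$. After each complete purchase, repeatedly kill any activation that owns dead claims of total value more than $\delta$. If the activation is attached to a direct claim, kill that claim. If it is in a bin, repair the bin.

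Let $W_0$ be the total weight of all roots. For $g\ge1$, let $W_g$ be the total weight of all claims of generation $g$, and let $Y_g(\lambda)$ be the set of those with weight at least $\lambda$. These definitions include dead records.

**Lemma 4.** *The dead roots have total weight at most $\sum_{g\ge1}(2/\delta)^g\,2^{-\rho_g}W_g$.*

*Proof.* A repair kills at most one claim of each weight. So an insertion at weight $\lambda$ kills weight at most $2^{1-\rho_g}\lambda$, and killing an activation of weight $\lambda$ kills claims of total weight at most $2\lambda$. If $D_g$ is the weight of the dead activations of generation $g$, then
$$\delta D_{g-1}\le 2D_g+2^{1-\rho_g}W_g.$$
Iterate this inequality. ∎

## 4. The first plan

Set $\tau=2^{-15}$ and $\gamma=32\tau=2^{-10}$. Let $h$ be least with $n(16\eta)^h\le\gamma$, so $h=O(1+\log n/\log(1/\eta))$. The *standard path* is the scheme $0\to1\to\dots\to h$ with moduli
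$$r_0=16,\qquad r_d=16\cdot4^{\lfloor\log d\rfloor}\quad(d\ge1).$$

**Lemma 5.** *If an ideal solution exists, one can find in time $n^{O(h)}$ a set $B$ and groups as in Lemma 1, and a plan on the standard path whose bundle values lie in $[\tau/2,1]$.*

*Proof.* Take a point of (1) and apply Lemma 1. Let $N$ be the number of groups. If $N=0$, the empty plan suffices. Otherwise we find either a plan or an inequality separating the point from all ideal solutions.

*The procedures.* A record of generation $g$ and weight $2^{-\ell}$ gets type $(g,\ell\bmod r_g)$. Each type with $g\ge1$ is a bin. There are no direct claims, and $\delta=\tau/2$. A failed call to either procedure below undoes all its changes.

- **Grow**$(p,g,\lambda)$ fails if $g=h$. Otherwise it calls Claim$(e,g+1,v(e)\lambda)$ for the pairs $e$ of $p$ in turn. As soon as the successful pairs have total value at least $\tau$, it returns an activation owning their claims. If this never happens, it fails.
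- **Claim**$(e,g,\lambda)$ inserts $e$ alone if possible. Otherwise it tries Grow$(q,g,\lambda)$ for each player $q$ with $V(\lambda)+e-q$ independent. At the first success it inserts $e$ with that activation. If there is no success, it fails.

Grow changes only bins of later generations, so the insertion is legal. Every activation owns claims of value less than $2\tau$. Hence a call Grow$(p,g,\lambda)$ adds claims of total weight at most $(2\tau)^i\lambda$ in generation $g+i$.

Give each group a bid $\lambda_G=1$. While $\sum_G\lambda_G<2N$ and some group $G$ has no live root, try Grow$(p,0,\lambda_G)$ for the players $p\in G$. Keep the first successful purchase and clean up. If all calls fail, double $\lambda_G$.

Since $r_g\ge5g$, Lemma 4 bounds the weight of dead roots by $\sum_g8^g2^{-5g}W_0=W_0/3$. The live roots weigh at most $\sum_G\lambda_G\le4N$. Thus $W_0\le6N$, and the loop takes time $n^{O(h)}$.

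If every group has a live root, the live records form the required plan. For each agent, use the live claims of any one of its live activations as its bundle. It remains to treat the case $\sum_G\lambda_G\ge2N$.

*Measuring obstruction.* Fix any ideal solution, and let $Z$ be the map of Lemma 2 for $S^*$, which is supported by $L$. For $p\in L$ and $e\in S^*$, define the following functions of the ledger, starting from $\varphi_h\equiv1$:
$$\psi_g(e,\lambda)=\int_0^1\mathbf 1\Big[e\in Z\big(Y_g(\lambda)\cup\{q\in L:\varphi_g(q,\lambda)\ge\theta\}\big)\Big]\,d\theta,$$
$$\varphi_{g-1}(p,\lambda)=16\sum_{e\in S^*_p}v(e)\,\psi_g(e,v(e)\lambda).$$
They are nondecreasing as records are added. Let $\Phi_g=\sum_\lambda\sum_{p\in L}\lambda\varphi_g(p,\lambda)$, summed over powers of two $\lambda\le2N\eta^g$. Lemma 2(b) gives
$$\Phi_{g-1}\le16(\Phi_g+2W_g),\qquad \Delta\Phi_{g-1}\le16(\Delta\Phi_g+2\Delta W_g), \tag{2}$$
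where $\Delta$ denotes the increase caused by adding any set of records.

We show by downward induction on $g$ that Grow$(p,g,\lambda)$ succeeds if $\varphi_g(p,\lambda)<1/2$ when it is called, and that Claim$(e,g,\lambda)$ succeeds if $\psi_g(e,\lambda)<1/2$. The assertion about Grow is vacuous for $g=h$.

For Claim, the integrand is nonincreasing in $\theta$, so it vanishes at $\theta=1/2$. By Lemma 2(c), either $e$ can be inserted alone, or some eligible $q\in L$ has $\varphi_g(q,\lambda)<1/2$. In both cases Claim succeeds.

Now suppose Grow fails, and consider the ledger just before its changes are undone. By (2),
$$\lambda\,\Delta\varphi_g(p,\lambda)\le\Delta\Phi_g\le2\lambda\sum_{i\ge1}\gamma^i<\lambda/2.$$
So $\varphi_g(p,\lambda)<1$ still holds. The pairs $e\in S^*_p$ with $\psi_{g+1}(e,v(e)\lambda)\ge1/2$ therefore have total value less than $1/8$. The others have value more than $1/8>\tau$. By monotonicity and induction, each of them succeeded when it was tried. This is a contradiction.

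*The cut.* Group $G$ failed at the bids $1,2,\dots,\lambda_G/2$. At each such bid, every $p\in G\cap L$ has $\varphi_0\ge1/2$. Also $\Phi_h\le4Nn\eta^h$, so (2) gives $\Phi_0\le4\gamma N+3\gamma W_0\le22\gamma N$. Hence
$$\sum_G(\lambda_G-1)|G\cap L|\le2\Phi_0\le N/16,\qquad\text{whereas}\qquad\sum_G(\lambda_G-1)\,y(G)\ge N/8.$$
This separates our point from every ideal solution by an inequality with integer coefficients of size $O(n)$.

Run the ellipsoid method [GLS] on (1) with these cuts. After polynomially many iterations, it either has produced a plan or has shown that (1) and the cuts are inconsistent. The latter is impossible if an ideal solution exists. ∎

From now on, $B$ and the groups are fixed.

## 5. Rebuilding a block of a plan

Let $x_0$ be a sufficiently large absolute constant of the form $2^{2^i}$. For $x\ge x_0$ of the same form, put
$$w=x^{14},\qquad P=x^{20},\qquad\rho=16P^2.$$
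We assume $\eta\le\tau/64$.

A scheme has *stem $s$* if it begins with the standard path $0\to\dots\to s$, no other arc enters these states, and no other arc leaves $0,\dots,s-1$. The states other than $0,\dots,s-1$ form the *body*. A stem can always be regarded as shorter, which enlarges the body.

The scheme has *period $P$* if the body states have *phases* in $\mathbb Z/P$ such that state $s$ has phase $s$ and every arc adds 1 to the phase. A phase is *open* if some state in the preceding phase has spread greater than 1.

Consider a plan on such a scheme, and let $w<K\le P$. For $0\le g\le K$, call phase $s+g$ *generation $g$*. Generations $1,\dots,w$ form the *window*. Generation $g$ is *thinning* if $g<w$ and $g\equiv x\pmod{2x}$. Assume the following.

**(H1)** There are at most $2^{x^{10}}$ types and at most $x^{10}$ open phases. All spreads are at most 4, and all bundle values lie in $[\tau/16,1]$.

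**(H2)** All body moduli are at least $\rho$. On every walk $c_0,\dots,c_g$ from generation 0 with $g\le w$ or $g=K-1$, the last modulus is a smallest one.

**(H3)** We have chosen a *snapshot* generation $g^*$ with $w<g^*<K-1$, and four disjoint sets of *special* generations. These lie in $\{1,\dots,K-2\}$ and are not open.

- *Boost* generations: at least one among any $2x^{12}$ consecutive generations in $1,\dots,K-1$.
- *Offset* generations: $\log\rho$ of them, all in the window.
- *Code* generations: all after $g^*$, and enough to encode a type of generation $g^*$ using one bit each.
- *Doubling* generations: $d$ of them, all after the window, where $d\ge0$ is least such that $2^d\rho$ is at least every modulus in generation $K-1$.

**Lemma 6.** *In time $2^{\mathrm{poly}(x)}\mathrm{poly}(n)$, one can replace the states of generations $1,\dots,K-1$ and obtain a plan with the same stem and period such that:*

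*(a) Spreads remain at most 4, and only special generations become newly open.*

*(b) Let $b(g)$ count the open or special generations among $1,\dots,g$. For $w<g<K$, generation $g$ has at most $4^{b(g)}$ states. For $g\le w$, it has at most $4^{b(g)}$ times as many states as generation 0.*

*(c) For $w<g<K-1$, the modulus is $\rho$, doubled once for each doubling generation up to $g$. In every other generation, only old moduli of that generation occur.*

*(d) Every new bundle is a subset of an old bundle of the same generation. If the old value is $v$, the new value is at least $v-2/x$, or at least $v/4-2/x$ in a thinning generation. Bundles outside generations $0,\dots,K-1$ are unchanged.*

The gain is in (b): after the window, the number of states no longer depends on the number in generation 0.

*Proof.* **Step 1: classes.** A *route* is a sequence of old types $t_0,\dots,t_g$, where $t_0=(c_0,0)$ lies in generation 0 and each type is a 0-successor of the preceding one. A route is determined by $c_0$ and one *symbol* in $\{1,\dots,4\}$ for each open generation, namely the index of the chosen successor. By (H2), the second coordinate of $t_g$ is zero if $g\le w$ or $g=K-1$.

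Let $R$ be the largest old modulus. A *class* $\omega$ is a route together with a *label* $\ell\in\mathbb Z/R$. It represents the old type $t(\omega)$ obtained by adding $\ell$ to the second coordinate of $t_g$. Write $A_\omega,X_\omega,f_\omega,Z_\omega$ for the sets and the maps of Lemma 2 belonging to $t(\omega)$. Each generation has at most $M=2^{4x^{10}}$ classes.

Suppose a pair $e$ in the bundle of $(p,t(\omega))$ is assigned to $t'$. Exactly one class $\omega_e$ extends the route of $\omega$, has label $\ell+k(e)$, and represents $t'$. Conversely, $e$ and $\omega_e$ determine $p$ and $\omega$.

An agent of generation 0 with type $(c_0,a)$, where $0\le a<r(c_0)$, gets the class with route $(c_0,0)$ and label $a$.

**Step 2: the new scheme.** A *history* consists of a route, an *offset* in $\mathbb Z/\rho$, and one bit for each boost generation so far. Its *word* lists, in order of generation:

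- the route's symbol at each open generation;
- the boost bit at each boost generation;
- the next bit of the offset at each offset generation;
- the next bit of an encoding of $t_{g^*}$ at each code generation.

The new state of a history of length $g$ is $(g,c_0,\text{word})$ in the window, and $(g,\text{word})$ after it. At length 0 it is $c_0$. Arcs correspond to extending a history by one step.

In the window and in generation $K-1$, the new state determines the last old state $c_g$ of the route. For generation $K-1$, this follows from the code and the later symbols. Give these states modulus $r(c_g)$, and give the others the moduli in (c). A state of generation $K-1$ inherits the outgoing arcs of $c_{K-1}$.

Along arcs into generations $1,\dots,K-1$, the modulus increases only at doubling generations, and there by a factor of at most 2. This proves (a)–(c).

Each record will carry a history and a label, and hence a class. Its *new type* is its new state together with its label reduced by that state's modulus. In the window and in generation $K-1$, the new type determines the old type represented.

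Claims in the window are direct. Each later new type is a bin. We use $\delta=1/x$ and $\rho_g=\rho$.

**Step 3: prices.** Given the ledger, define prices $\varphi(p,\omega)$ for $p\in A_\omega$ and $\psi(e,\omega)$ for $e\in X_\omega$ by downward recursion. In generation $K-1$, put $\varphi=0$. In generation $g>w$, put
$$\psi(e,\omega)=\sup\Big\{\theta>0:\ e\in Z_\omega\big(Y_g(\theta)\cup\{q\in A_\omega:\varphi(q,\omega)\ge\theta\}\big)\Big\},$$
with $\sup\emptyset=0$. In the window, put $\psi(e,\omega)=\varphi(f_\omega(e),\omega)$, or 0 if $f_\omega(e)$ is undefined. In generations $g<K-1$, let $\varphi(p,\omega)$ be the sum of $\psi(e,\omega_e)$ over the old bundle of $(p,t(\omega))$, halved if $g$ is thinning.

Prices are nondecreasing as the ledger grows. Integrating Lemma 2(b) over $\theta$ gives
$$\sum_e\psi(e,\omega)\le W_g+\sum_q\varphi(q,\omega).$$
In the window this holds without $W_g$, because $f_\omega$ is injective.

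Sum over classes, using that $(e,\omega_e)$ determines $(p,\omega)$. There are $T=x^{13}/2$ thinning generations, all before generation $w$. The total price $\Phi$ of the agents of generation 0 therefore satisfies
$$\Phi\le2^{-T}M\sum_{g\ge1}W_g. \tag{3}$$

**Step 4: one purchase.** Put $D=2x^{12}$ and $Q=x^D$. Take an agent of generation 0 without a live root, and freeze all prices for the duration of its purchase. Let its price be $\varphi_0$ and its label $\ell_0$. Give the root the least power-of-two weight
$$\lambda_0\ge1+PQ^2\varphi_0.$$
All records of the purchase have offset $(\ell_0+\log\lambda_0)\bmod\rho$.

Proceed one generation at a time. An activation in generation $g<K-1$, with class $\omega$, price $\varphi$ and weight $\lambda$, selects pairs from its old bundle as follows. Let $v$ be the value of that bundle.

1. If $g$ is thinning, sort the pairs by increasing ratio of price to value, and keep the shortest prefix of value at least $v/4$. Its value is at most $v/2$. Thus, whether or not $g$ is thinning, the remaining pairs have total price at most $\varphi$.
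2. Discard the pairs of price greater than $x\varphi v(e)$. They have total value at most $1/x$.
3. Each remaining pair $e$ becomes a claim of class $\omega_e$ and weight $v(e)\lambda$. If $g+1$ is a boost generation and this weight is at most $Q\psi(e,\omega_e)$, multiply the weight by $Q$. The boost bit records whether this happened.

A direct claim $e$ of class $\omega$ gets an activation of $f_\omega(e)$, if this is defined. The other claims of a generation are inserted in increasing order of weight, breaking ties by increasing price. An attached activation inherits the history and label of its claim. We show below that it can be chosen with price at most that of its claim.

A record with label $\ell$ and $\beta$ boosts has log-weight congruent to $\text{offset}-\ell+\beta\log Q$ modulo $\rho$. This residue is determined by its bin, as Section 3 requires.

*Weights exceed prices.* Inductively, a record $i$ generations after the last boost generation (or generation 0) has weight greater than $x^{D-i}$ times its price. Indeed, by rule 2 each generation reduces this ratio by a factor of at most $x$. The next boost generation comes within $D$ steps, and rule 3 then restores the factor $Q$. In particular, every claim has weight greater than its price.

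*There are no duplicates.* Within one purchase, the new type and weight of a record determine its class. The word gives the route and the boosts, and the weight then gives the label. Together with the pair of a claim, they also determine the player, new type and weight of its owner.

By induction on the generation, no two claims of the purchase agree in pair, new type and weight, and no two activations agree in player, new type and weight. For activations in the window, this uses injectivity of $f_\omega$. In a bin, it holds because an activated player leaves the view.

*Insertion is possible.* Consider a claim $e$ of generation $g>w$, with class $\omega$, weight $\lambda$ and price $\psi<\lambda$. Choose $\theta\in(\psi,\lambda]$ so close to $\psi$ that no $\varphi(q,\omega)$ lies strictly between them. Put
$$Y=Y_g(\theta)\cup\{q\in A_\omega:\varphi(q,\omega)\ge\theta\},$$
using the ledger from before this purchase.

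Claims in $V(\lambda)$ from earlier purchases lie in $Y$. Those from the current purchase have weight exactly $\lambda$, by the insertion order. They therefore have class $\omega$ and price at most $\psi$. Together with $e$, they are distinct elements of $X_\omega\setminus Z_\omega(Y)$. By Lemma 2(c), we can insert $e$ alone or with a player of price at most $\psi$.

*Each generation weighs at most $2\lambda_0$.* The total price of the records does not increase from one generation to the next, so the claims of each generation have total price at most $\varphi_0$. A boosted claim weighs at most $Q^2$ times its price. Since bundle values are at most 1, the total weight grows by at most $Q^2\varphi_0$ per generation. It thus stays at most $\lambda_0+PQ^2\varphi_0\le2\lambda_0$.

**Step 5: termination.** Make purchases and clean up until every agent of generation 0 has a live root. By Step 4, $W_g\le2W_0$. By Lemma 4, the dead roots weigh at most
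$$2P(2x)^P2^{-\rho}W_0\le W_0/2.$$
Let $N'$ be the number of agents of generation 0. Each has at most one live root, and prices never decrease. Using (3),
$$W_0\le4(N'+PQ^2\Phi)\le4N'+8P^2Q^2M2^{-T}W_0\le4N'+W_0/2.$$
The last step holds because $\log(P^2Q^2M)=O(x^{12}\log x)$ and $T=x^{13}/2$.

Every root weighs at least 1, so there are at most $8N'$ purchases. Since there are no duplicates and $k(e)=O(\log n)$, each purchase has size $2^{\mathrm{poly}(x)}\mathrm{poly}(n)$. Prices and insertions require only bipartite matching computations. This gives the running time.

**Step 6: the new plan.** For each new type, let $A_t$ and $X_t$ consist of the players and pairs of its live records. For bins, support follows from the views. In the window it follows from Lemma 2(a), since the activation attached to a live direct claim is live. The sets $A_t$ and $X_t$ of the retained types are unchanged.

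An agent of generation less than $K-1$ takes as its bundle the live claims of one of its live activations. An agent of generation $K-1$ takes its player's bundle at the old type it represents. The successor condition holds by the definition of labels. Rules 1 and 2 and the choice $\delta=1/x$ give (d). ∎

## 6. Reducing the number of types

Call a plan *$x$-regular* if its scheme has stem $2P$, period $P$, no open phase other than 0, spreads at most 4, body moduli in $[\rho,2^{x^2}]$, and at most $2^{x^8}$ types.

A *round* turns an $x$-regular plan into a $\sqrt x$-regular plan. Its first application of Lemma 6 spreads the code bits thinly over the period. Further applications then work backwards through the period, each removing the dependence on earlier bits. We verify the bundle values needed for (H1) in Section 7.

Put $u=x^{10}$ and $S=x^6$. Divide the period into segments
$$I_j=\{jw+1,\dots,(j+1)w\},\qquad 0\le j<S.$$
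Apply Lemma 6 in the following passes, shortening the stem as indicated.

| Pass | Stem $s$ | $K$ | Segments (window first) | $g^*$ |
|---|---|---|---|---|
| A | $2P$ | $P$ | $I_0,\dots,I_{S-1}$ | $w+1$ |
| B | $2P-2w$ | $4w$ | $I_{S-2},I_{S-1},I_0,I_1$ | $3w+1$ |
| C$_j$, for $j=S-3,\dots,1$ | $P+jw$ | $3w$ | $I_j,I_{j+1},I_{j+2}$ | $2w+1$ |

In every pass, cut each of its segments into $x^2$ intervals of length $x^{12}$. In each interval, choose one boost generation at an unused even multiple of $u$, other than the end of the segment. Place all other special generations at unused odd multiples of $u$, as follows.

- Every pass has $\log\rho\le x^2$ offset generations in its window.
- Pass A has $x^8$ code generations, at most $2x^2$ in each of $I_1,\dots,I_{S-2}$. It has at most $x^2$ doubling generations, all in $I_{S-1}$.
- Every later pass has $x^3$ code generations in its last segment, and no doubling generations.

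Each segment occurs in at most four passes, and is the last segment of at most one pass after A. It has at most $4x^2$ open phases after A, and at most $2x^3$ at any time. An interval contains $x^2/2$ even multiples of $u$, and a segment contains $x^4/2$ odd ones. So there is room for all these choices.

**Checking (H2).** In pass A, none of the generations $1,\dots,P-1$ is open, so moduli do not increase along the relevant walks. After A, all moduli in $I_1,\dots,I_{S-2}$ equal $\rho$. So do those of the stem states $P,\dots,2P-1$. This gives (H2) for B. After B, all body moduli equal $\rho$, and the remaining passes preserve this. Hence no pass after A needs doubling generations.

**Checking (H3).** For A, regularity shows that $x^8$ code bits suffice. In each later pass, the snapshot is generation $w+1$ of the preceding pass. The window of that preceding pass had been touched only by that pass and by A, so it had at most $6x^2$ open or special generations. By Lemma 6(b,c), the snapshot has at most $\rho\,4^{6x^2}\le2^{x^3}$ types.

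**Checking the counts in (H1).** There are always at most $2x^9$ open phases. After A there are $2^{O(x^8)}$ types. In a later pass, each generation beyond the window gets $2^{O(x^3)}$ states. Each window generation gets at most $2^{O(x^3)}$ times as many states as generation 0. Apart from one stem state, that generation was last replaced by A, or beyond the window of B. So there are always $2^{O(x^8)}$ types.

**The outcome.** At the end, every phase outside $I_1$ was last replaced beyond the window of a pass other than A. It therefore has $2^{O(x^3)}$ states. This includes phase $w$, which is generation 0 of the last pass. Hence that pass's window $I_1$ obeys the same bound. In total there are at most $2^{x^4}$ types.

Let $x'=\sqrt x$, whose period is $P'=x^{10}=u$. Shorten the stem to $2P'$ and reduce phases modulo $P'$. All open phases were multiples of $u$. Along the former stem, the modulus increases only at powers of two, and these are multiples of $P'$. So only phase 0 can be open. The body moduli lie between $16P'^2$ and $\rho\le2^{x}=2^{x'^2}$. The plan is therefore $x'$-regular.

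## 7. Proof of the theorem

Obtain a plan from Lemma 5. Let $x$ be the least number of the form $2^{2^i}$ with $x\ge\max(x_0,\log h)$. If necessary, extend the standard path by empty states to length $2x^{20}$. The plan is now $x$-regular.

Perform rounds with parameters $x,\sqrt x,\dots,x_0$. Since $x=O((\log\log n)^2)$, they take polynomial time in total. The final plan has at most $m_0=2^{x_0^4}$ types.

It remains to bound the bundle values. Trace any bundle back through the containing bundles given by Lemma 6(d). Its phase is preserved within each round, and is reduced modulo the new period between rounds.

*The bundle is thinned at most once.* Within a round, the windows are distinct segments. Moreover, a bundle thinned in round $x$ has phase congruent to $x$ modulo $2x$. In any later round $x'$, its phase is therefore 0 modulo $2x'$, so it is not thinned again.

In round $x$, at most five passes affect a given phase. All other losses thus total at most
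$$\sum_x\frac{10}{x}\le\frac{20}{x_0}\le\frac{\tau}{16}.$$
Every bundle therefore has value at least $\frac14\cdot\frac\tau2-\frac\tau{16}=\frac\tau{16}$ at all times. By induction over the passes, this also establishes the remaining part of (H1).

Put $\eta_0=\tau/(64m_0)$, an absolute constant. For every power of two $\eta\le\eta_0$, Lemma 3 turns the final plan into an allocation of value at least $\eta$.

Finally, set $\alpha_0=2/\eta_0$. Given $\alpha\ge\alpha_0$, take $\eta$ to be the power of two in $[1/\alpha,2/\alpha)$. Each step of the binary search takes time $n^{O(h)}=n^{O(1+\log n/\log\alpha)}$, up to a polynomial in the input length. ∎
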